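\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Beyond the square-root barrier]{The M\"obius function in progressions beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Generalized Riemann Hypothesis gives cancellation in the sum of $\mu(n)$ over $n\le x$, $n\equiv a \pmod q$, only when $x$ exceeds $q^2$. A conjecture of Harper, suggested by multiplicative chaos, would lower this threshold by a power of $\log\log q$. We lower it by a power of $q$, unconditionally, for almost all primes $q$ and for all residue classes at once: when $x=q^{2-\delta}$ the sum is $O(\sqrt\delta\,x/q)$. The main ingredient is a trilinear estimate that improves on the large sieve, and which we prove using the Gowers $U^3$ norm.
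\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the M\"obius function in progressions whose modulus is larger than the square root of the integers involved. We state the result first, and then explain how the question arose from the study of random multiplicative functions.

\begin{corollary}\label{cor}
For every $\varepsilon>0$ there is a $\delta>0$ with the following property. If $Q$ is large and $Q^{2-\delta}\le x\le Q^{2+\delta}$, then all but at most $Q^{1-\delta}$ of the primes $q\in(Q,2Q]$ satisfy
\begin{equation}\label{1.1}
\max_{a \bmod q}\Big|\sum_{\substack{n\le x\\ n\equiv a\ (\mathrm{mod}\ q)}}\mu(n)\Big|\le \varepsilon\,\frac xq .
\end{equation}
The same is true of the Liouville function $\lambda$.
\end{corollary}

For $q\nmid a$ the sum in \eqref{1.1} is the average of $\overline\chi(a)\sum_{n\le x}\mu(n)\chi(n)$ over the characters modulo $q$. Square-root cancellation for each $\chi$ bounds it by about $\sqrt x$, which is worse than trivial once $x<q^2$. This is the square-root barrier. Both the Generalized Riemann Hypothesis (GRH) and the Bombieri--Vinogradov theorem stop there.

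Harper \cite{H1} found that the partial sums of a random multiplicative function are typically of size only $\sqrt x/(\log\log x)^{1/4}$. Soundararajan and Zaman \cite{SZ} explain this phenomenon, and its source in multiplicative chaos, through a model problem. Harper \cite{H2} went on to conjecture that
\begin{equation}\label{1.2}
\frac1{q-1}\sum_{\chi \bmod q}\Big|\sum_{n\le x}\mu(n)\chi(n)\Big|\ll\frac{\sqrt x}{(\log\log x)^{1/4}}
\end{equation}
for $x$ up to any fixed power of $q$, and he observed that estimates of this kind would break the barrier. Wang and Xu \cite{WX} proved the version of \eqref{1.2} for $\lambda$, assuming GRH and the Ratios Conjecture. Under these hypotheses they deduced cancellation in all classes for every prime $q\le\sqrt x(\log\log x)^b$, with any fixed $b<\frac14$. Corollary \ref{cor} needs no hypothesis, and it gives cancellation for $q$ as large as $x^{1/2+o(1)}$, however slowly the $o(1)$ decays.

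We should be clear about what is not proved. A thin set of moduli is left out, and we do not establish \eqref{1.2}. Nor do we obtain the analogous statement for primes, since we use the fact that a typical integer has a small prime factor. Multiplicative chaos plays no part in the proof. Indeed \eqref{1.2} is expected to be sharp, so a gain of a power of $q$ must come from cancellation between different characters.

We close with some related work. For a \emph{fixed} residue class there are many results beyond the barrier on average over $q$. See Bombieri, Friedlander and Iwaniec \cite{BFI} for primes, and Green \cite{Gr} and Granville and Shao \cite{GS} for multiplicative functions. Those methods do not allow $a$ to vary arbitrarily with $q$. Maynard \cite{May} treats primes uniformly in $a$, but his moduli must have a factor of a prescribed size, so they cannot be prime. The weaker problem of finding both signs of $\lambda$ in every class is studied by Ford and Radziwi{\l}{\l} \cite{FR} and by Matom\"aki and Ter\"av\"ainen \cite{MT2}, for $x$ larger than $q^2$.

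\section{Preliminaries}

Throughout, $Q$ is a large integer and $q$ is a prime in $(Q,2Q]$. We write $e(t)=e^{2\pi it}$, and $\bar n$ for the inverse of $n$ modulo $q$. The notation $A\lesssim B$ means that $|A|\le Q^{o(1)}B$ as $Q\to\infty$, with $\delta$, $\kappa$ and all smooth cutoffs held fixed. For a finitely supported sequence $F$ put
\[
\Delta(F;q)=\max_{q\nmid a}\Big|\sum_{n\equiv a\ (q)}F(n)-\frac1{q-1}\sum_{q\nmid n}F(n)\Big|.
\]
We shall prove the following more general statement.

\begin{theorem}\label{main}
Fix $0<\delta<1$. Let $Q$ be large in terms of $\delta$, and let $Q^{2-\delta}\le x\le Q^{2+\delta}$. Let $g$ be a multiplicative function with $|g|\le1$ that is constant on the primes in $(x^{1/20},x]$. Then, for all but at most $Q^{1-\delta}$ primes $q\in(Q,2Q]$,
\[
\Delta(g\ind_{[1,x]};q)\le C\sqrt\delta\;\frac xq,
\]
where $C$ is an absolute constant.
\end{theorem}

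Corollary \ref{cor} follows, because the prime number theorem handles both the main term and the class $a=0$.

We use the large sieve, upper bound sieves and Weil's bounds freely (see \cite{IK}). In particular, if each $F_q$ is a function modulo $q$ with mean zero, then the dual large sieve gives, for any interval $I$ of length $O(Q^2)$,
\begin{equation}\label{LS}
\sum_{m\in I}\Big|\frac1Q\sum_qF_q(m)\Big|^2\ll\sum_q\frac1q\sum_{y\bmod q}|F_q(y)|^2 .
\end{equation}
We also borrow two deeper results. The first is \cite[Theorem 1.2]{Y}, summed over dyadic ranges, and the second is a special case of \cite[Theorem 1.1]{FK}.

\begin{lemma}[Young]\label{young}
Let $c_{u,v}$ be supported on coprime positive integers $u,v$ with $uv\le X$. For any $\varepsilon>0$,
\[
\sum_q\sum_{b=1}^{q-1}\Big|\sum_{q\nmid uv}c_{u,v}\,e\Big(\frac{bu\bar v}q\Big)\Big|^2\ll_\varepsilon(Q^2+X)^{1+\varepsilon}\sum_{u,v}|c_{u,v}|^2 .
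\]
\end{lemma}

\begin{lemma}[Fouvry--Katz]\label{FK}
Let $V$ be a locally closed subscheme of $\A^n_\Z$ with $\dim V_{\mathbb C}=d$. There is a nonzero $P\in\Z[s_1,\dots,s_n]$ such that $\sum_{v\in V(\F_q)}e(s\cdot v/q)\ll_V q^{d/2}$ whenever $q\nmid P(s)$.
\end{lemma}

The facts that we need about $\ell$-adic cohomology are recalled in Section \ref{sec:sheaf}. In the next section we reduce the theorem to two propositions. Part I proves the first of these, which is the heart of the paper, and Part II proves the second.

\section{Deducing Theorem \ref{main} from two propositions}

\begin{proposition}\label{tri}
Fix $\kappa>0$. Let $D$ and $N$ be integers with $D\ge Q^\kappa$ and $Q^{4/5}\le N\le Q/D^2$, and put $M=Q^2/(ND)$. Let $\alpha,\beta,\gamma$ be sequences bounded by $1$. Suppose that $\alpha$ is supported on a subinterval of $[1,Q^2]$ of length $M$, that $\beta$ is supported on $[1,N]$, and that $\gamma$ is supported on $[1,D]$. Then
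\[
\sum_q\Delta(\alpha*\beta*\gamma;q)\lesssim Q^2D^{-1/320}.
\]
\end{proposition}

Here the large sieve and the trivial estimate both give $Q^2$.

\begin{proposition}\label{two}
Let $\alpha$ be bounded by $1$ and supported on $[1,A]$, with $A\le Q^{5/6}$. For $i=1,2$ let $v_i(n)=V_i(n/N_i)$, where $N_i\ge1$ and $V_i$ is a smooth function supported on $[\frac12,2]$, each of whose derivatives is $\lesssim1$. If $Q^{7/6}\le N_1N_2\le Q^3$, then for every $q$
\[
\Delta(\alpha*v_1*v_2;q)\lesssim (AN_1N_2)^{1/2}Q^{-1/3600}.
\]
\end{proposition}

Following Matom\"aki and Ter\"av\"ainen \cite{MT1}, we extract a small prime factor by Ramar\'e's identity and then decompose what remains. The exponent $\frac25$ enters for the same reason as in \cite[Lemma 3.1]{Poly}.

We may assume that $\delta$ is small. Put $\eta=\sqrt\delta$ and $y=x^{1/20}$, and let $z$ be the value of $g$ on the primes in $(y,x]$. Let $\mathcal P$ be the set of primes in $(Q^{1000\delta},x^\eta]$, and let $\omega(n)$ count the primes of $\mathcal P$ that divide $n$. Call an integer \emph{friable} if every prime power dividing it is at most $y$. Let $\mathcal R$ be the set of positive integers with no prime factor $\le y$. Define
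\[
\gamma=g\ind_{\mathcal P},\qquad g_1(s)=\frac{g(s)\ind_{s\text{ friable}}}{1+\omega(s)},\qquad g_2=\sum_{k=0}^{20}\binom zk(\ind_{\mathcal R}-\ind_{\{1\}})^{*k}.
\]
On $[1,x]$ we have $g_2=d_z\ind_{\mathcal R}$, where $d_z(n)$ is the $n$th coefficient of $\zeta(s)^z$, so $|g_2|\le1$ there. Also $g_2$ is a linear combination of the functions $\ind_{\mathcal R}^{*k}$, $k\le20$, with bounded coefficients.

Fix a smooth $\psi\ge0$, supported on $[\frac12,2]$, with $\sum_{j\ge0}\psi(t/2^j)=1$ for $t\ge1$. Let $g_1'(s)=g_1(s)\sum_{2^j>x^{7\eta}}\psi(s/2^j)$. Fix a smooth $0\le V\le1$, supported on $[\eta,1]$ and equal to $1$ on $[2\eta,1-\eta]$, and put
\[
G(n)=V(n/x)\,(\gamma*g_1'*g_2)(n).
\]
Then $|G|\le1$. Moreover $G(n)=g(n)$ for $n\le x$, except in the following cases. In each we record how many such $n$ lie in a given reduced class modulo $q$.
\begin{itemize}
\item $V(n/x)\ne1$. There are $O(\eta x/q)$ of these.
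\item $\omega(n)=0$. By the sieve there are $O(\delta\eta^{-1}x/q)$ of these.
\item $n=sr$ with $s\le2x^{8\eta}$ and $r\in\mathcal R$. By the sieve their number is $\ll\sum_sx/(sq\log y)\ll\eta x/q$.
\item $l^2\mid n$ for some $l>Q^\delta$. There are $O(xQ^{-\delta}/q+x^{2/5})$ of these, as we see by fixing $l$ when $l\le x^{1/3}$, and fixing $n/l^2$ otherwise.
\end{itemize}
The implied constants here are absolute. By Markov's inequality it is therefore enough to prove that
\begin{equation}\label{3.1}
\sum_q\Delta(G;q)\lesssim xQ^{-2\delta}.
\end{equation}
From now on constants may depend on $\delta$.

Use $\psi$ to localize every variable, write $1/(1+\omega(s))=\int_0^1u^{\omega(s)}du$, and remove $V$ by Mellin inversion. Here and below, Mellin inversion twists each factor by $n^{it}$, and the part $|t|>Q^{o(1)}$ is negligible. We are left with convolutions of $k+2$ factors. One comes from $\gamma$ and has size $D$, where $Q^{1000\delta}\ll D\ll x^\eta$. One is a \emph{friable factor} $h(s)\psi(s/S)$ with $S>x^{7\eta}$, meaning that $h$ is multiplicative, bounded by $1$ and supported on friable integers. The others come from $\ind_{\mathcal R}$ and have sizes $R_1,\dots,R_k$. We have $DSR_1\cdots R_k\asymp x$.

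Put $T=x^{2/5+\eta}$ and $T'=x^{1/2-3\eta}$. Suppose that some of the factors other than $\gamma$ have total size $N$ with $T\ll N\ll T'$. Call their convolution $\beta$, and cut the support of the remaining convolution $\alpha$ into $O(1+x/Q^2)$ intervals. Proposition \ref{tri} and the divisor bound show that the contribution to \eqref{3.1} is $\lesssim(x+Q^2)D^{-1/320}\ll xQ^{-2\delta}$.

The same bound holds if some of these factors have total size $A\le T$, and a further friable factor has size $S'\ge T/A$. To see this, write its variable as $s_1s_2$, where $s_1$ collects the prime power components, in increasing order of the primes, until $As_1\ge T/2$. Then $T/2\le As_1\le Ty\le T'$. After a dyadic decomposition, $s_1$ and $s_2$ are linked only by a smooth weight and by the condition that the largest prime factor of $s_1$ is less than the least prime factor of $s_2$. Mellin inversion and Perron's formula remove these links at the cost of a logarithm.

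For $I\subseteq\{1,\dots,k\}$ write $R_I=\prod_{i\in I}R_i$. By the last two paragraphs we may assume that every $I$ is either \emph{small}, meaning $SR_I<T$, or \emph{large}, meaning $R_I>T'$. Since $S>x^{7\eta}$, exactly one of $I$ and its complement is large. Hence every large $I$ has $R_I\gg x/(DT)\gg x^{3/5-2\eta}$. Let $I$ be a minimal large set. For $i\in I$ the set $I\setminus\{i\}$ is small, and so $R_i\gg Sx^{3/5-2\eta}/T\gg x^{1/5+4\eta}$. No two elements of $I$ can then form a small set, and therefore $|I|\le2$.

For $i\in I$ write $\ind_{\mathcal R}=\mu_y*1$, where $\mu_y$ is $\mu$ restricted to friable integers. Localize and separate the variables as before, and let $E_i$ be the sizes of the new friable factors. Put $A=SR_{I^c}<T$. If $A\prod_iE_i\ge T$, then one of the new factors can be split as above. Otherwise we have a convolution $\alpha*v_1*v_2$, where $\alpha$ is divisor bounded and has size $\ll DT\ll x^{2/5+2\eta}$. (When $|I|=1$ take $v_2(n)=\psi(n)$.) By Proposition \ref{two} it contributes $\lesssim\sqrt x\,Q^{1-1/3600}$. This proves \eqref{3.1}. \qed

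\bigskip
\begin{center}{\bf Part I: The trilinear estimate}\end{center}

\section{Plan for the proof of Proposition \ref{tri}}

We may assume that $\alpha,\beta,\gamma$ are real. Put $L=Q/(ND)$. The hypotheses give
\begin{equation}\label{4.1}
M=QL,\qquad D\le L,\qquad LD\le Q^{1/5},\qquad M\ge L^6D^5 .
\end{equation}
Let $\mathcal Q$ be the set of $q$ such that
\begin{equation}\label{4.2}
\Big|\sum_{d\le D}\chi(d)\Big|\le D^{4/5}\quad\text{for all non-principal }\chi \bmod q.
\end{equation}
Apply the large sieve to the $l$th power of this sum, where $l$ is minimal with $D^l\ge Q^2$. This shows that $\lesssim D^{2l/5}\le(Q^2D)^{2/5}$ primes lie outside $\mathcal Q$. Each of them has $\Delta\ll Q$, so they may be ignored. We write $\E_q$ for $Q^{-1}\sum_{q\in\mathcal Q}$, and note that $\E_q1\le1$.

Let $a_q$ be a class at which the maximum in $\Delta$ is attained, and define
\[
\sigma_q(y)=\pm\frac QN\sum_{n\le N}\beta(n)\Big(\ind_{ny\equiv a_q\,(q)}-\frac{\ind_{q\nmid y}}{q-1}\Big),\qquad
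\nu_q(m)=\frac1D\sum_{d\le D}\gamma(d)\sigma_q(dm).
\]
Both functions have mean zero modulo $q$. Put $f_0=\E_q\nu_q$. With the right choice of signs,
\begin{equation}\label{4.3}
\sum_{q\in\mathcal Q}\Delta(\alpha*\beta*\gamma;q)=ND\sum_m\alpha(m)f_0(m).
\end{equation}
Let $\phi(m)=\phi_0((m-m_0)/M)$, where $0\le\phi_0\le1$ is a fixed smooth function of compact support and $\phi=1$ on the support of $\alpha$. Let $I$ be an interval of length $O(M)$ that contains the support of $\phi$. Our main object is
\[
f=\phi f_0 .
\]
For $F:\Z\to\mathbb C$ of finite support put $\widehat F(\xi)=M^{-1}\sum_mF(m)e(-m\xi)$. Unmarked integrals are over $\mathbb R/\Z$. We also write
\[
f_h(m)=f(m)f(m+h),\qquad c(h)=\widehat{f_h}(0),\qquad \theta=\sum_h\int|\widehat{f_h}(\xi)|^4\,d\xi .
\]
Thus $\theta$ is the eighth power of the $U^3$ norm of $f$, normalized at scale $M$. Finally let $S_q$ be the set of classes $a_q\bar n$ with $1\le n\le ND$, and put $w=1+L\,\E_q\ind_{S_q}$. By the divisor bound,
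\begin{equation}\label{4.4}
|\nu_q|\lesssim1+L\ind_{S_q},\qquad |f|\lesssim w\ll L .
\end{equation}

Here is a loose description of the argument. If $f$ has size about $1$, then it is biased on the classes in $S_q$. These form a proportion $1/L$ of all classes, and each contains about $L$ points of $I$. A second moment just fails to exclude this, so we aim to show that a fourth moment is smaller than $1/L$. As in Gowers's work on four-term progressions \cite{Gow}, the fourth moment is controlled by the $U^3$ norm, and what we need is that $\theta$ be smaller than $L^{-4}$. We show, roughly, that averaging over $q$ reduces the eighth power of the $U^3$ norm by exactly the factor $L^{-4}$. The $U^3$ norm of $\sigma_q$ is bounded, and the average over $d$ supplies the last small saving.

We record these steps as four propositions.

\begin{proposition}\label{basic}
We have
\begin{gather}
\sum_{m\in I}w(m)^2\ll M,\qquad \sum_{m\in I}w(m)^3\lesssim ML^{1/2},\label{w}\\
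\int|\widehat f(\xi)|^4d\xi\lesssim\frac1{ML^4},\qquad \sum_hc(h)^4\lesssim\frac M{L^6}.\label{c}
\end{gather}
\end{proposition}

\begin{proposition}\label{local}
For $q\in\mathcal Q$ and $b,h\in\F_q$ put
\[
\Phi_q(b,h)=\frac1D\sum_{d\le D}\frac1q\sum_{y\bmod q}\sigma_q(dy)\sigma_q(dy+dh)\,e(-by/q).
\]
Then $q^{-1}\sum_{b,h}|\Phi_q(b,h)|^4\ll D^{-2/5}$.
\end{proposition}

\begin{proposition}\label{U3}
We have $\theta\lesssim L^{-4}D^{-1/10}$.
\end{proposition}

\begin{proposition}\label{fourth}
Put $J=\sqrt{LD}$ and $R=M/J$. Let $B(r,a)$ be the sum of $f(m)f(m')$ over ordered pairs $m\ne m'$ with $m\equiv m'\equiv a\pmod r$. Then
\[
\mathcal B:=\sum_{R<r\le4R}\ \sum_{a\bmod r}B(r,a)^2\lesssim\frac{M^2J^2}{L}D^{-1/40}.
\]
\end{proposition}

\begin{proof}[Deducing Proposition \ref{tri}]
We have $R\ge Q$ by \eqref{4.1}. Let $r=kq$, with $k$ an integer in $(R/Q,2R/Q]$. By \eqref{4.4}, the sums of $|\nu_q(a)|$ and of $\nu_q(a)^2$ over $a\bmod r$ are $\lesssim R$ and $\lesssim RL$ respectively. Split $m$ into classes modulo $r$ and apply Cauchy--Schwarz twice, to get
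\begin{align*}
\Big(\sum_mf(m)\nu_q(m)\Big)^2&\lesssim R\sum_{a\bmod r}|\nu_q(a)|\Big(B(r,a)+\sum_{m\equiv a\,(r)}f(m)^2\Big)\\
&\lesssim R\Big(RL\sum_{a\bmod r}B(r,a)^2\Big)^{1/2}+R\sum_m|\nu_q(m)|f(m)^2 .
\end{align*}
Now average over $k$ and apply $\E_q$. Each $r$ arises at most once, so the average of $\sum_aB(r,a)^2$ is $O(\mathcal B/R)$. By \eqref{w} and Proposition \ref{fourth},
\[
\Big(\sum_m\phi(m)f_0(m)^2\Big)^2\lesssim R(L\mathcal B)^{1/2}+RML^{1/2}\lesssim M^2\big(D^{-1/80}+D^{-1/2}\big).
\]
Hence $\sum_m|\alpha(m)f_0(m)|\lesssim MD^{-1/320}$, and \eqref{4.3} finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{basic}}

The first bound in \eqref{w} follows from \eqref{LS}, applied to $L\ind_{S_q}$ minus its mean. For the second, let $X$ be the set of $m\in I$ with $\Lambda\le w(m)<2\Lambda$. We must show that $\Lambda^3|X|\lesssim ML^{1/2}$. If $\Lambda\ll L^{1/2}$ this follows from the first bound, so suppose that $\Lambda/L^{1/2}$ is large. Put $Y=\E_q|X\cap S_q|$, so that $LY\gg\Lambda|X|$.

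As in Gallagher's larger sieve, we count pairs in $X\cap S_q$ that are congruent modulo $q$. Since $S_q$ consists of $Q/L$ classes, this gives $Y^2L/Q\ll Y+|X|^2/Q$. The last term can be absorbed on the left, and so $\Lambda|X|\ll LY\ll Q$. This suffices if $\Lambda\lesssim L^{3/4}$.

For larger $\Lambda$ we count quadruples. When $m\in S_q$ the residue of $a_q\bar m$ lies in $[1,Q/L]$. So the congruence $\bar m_1+\bar m_2\equiv\bar m_3+\bar m_4$ has $\gg|X\cap S_q|^4L/Q$ solutions in $X\cap S_q$. A quadruple from $X$ is a solution for only $O(1)$ primes $q$, unless $1/m_1+1/m_2=1/m_3+1/m_4$. That equation has $\lesssim|X|^2$ solutions, by the divisor bound, because
\begin{equation}\label{5.1}
\frac1m+\frac1{m'}=\frac uv\ne0\quad\text{implies}\quad(um-v)(um'-v)=v^2 .
\end{equation}
Therefore $\Lambda^4|X|^4L^{-3}\ll Y^4L\lesssim Q|X|^2+|X|^4$. Either $\Lambda\lesssim L^{3/4}$, or $\Lambda^2|X|\lesssim(QL^3)^{1/2}$. In the second case $\Lambda^3|X|\lesssim Q^{1/2}L^{5/2}\le Q$. This proves \eqref{w}.

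Next write $\nu_q(m)=\sum_{b=1}^{q-1}\widetilde\nu_q(b)e(bm/q)$. Then
\[
|\widetilde\nu_q(b)|\ll\frac1{ND}\Big|\sum_{n\le ND}(\beta*\gamma)(n)\,e(-ba_q\bar n/q)\Big|+\frac1Q .
\]
The square of the sum on the right is a sum over at most $(ND)^2$ fractions $u/v=1/n+1/n'$, with $uv\le2(ND)^3$ and $q\nmid uv$. Its coefficients are $\lesssim1$ by \eqref{5.1}. Since $(ND)^3\ge Q^2$, Lemma \ref{young} gives
\begin{equation}\label{5.2}
\E_q\sum_b|\widetilde\nu_q(b)|^4\lesssim\frac{ND}Q=\frac1L .
\end{equation}

Put $W(\xi)=\sum_{k\in\Z}(1+M^2(\xi+k)^2)^{-1}$. Its Fourier coefficients are $\frac\pi Me^{-2\pi|h|/M}$, and $\widehat\phi(\xi)\ll W(\xi)$. The fractions $b/q$ are $\gg Q^{-2}$ apart, so
\begin{equation}\label{5.3}
\E_q\sum_{b=1}^{q-1}W(\xi-b/q)\ll\frac1L .
\end{equation}
By H\"older's inequality it follows that, for $p=2$ and $p=4$,
\begin{equation}\label{5.4}
|\widehat f(\xi)|^p\ll L^{1-p}\,\E_q\sum_{b=1}^{q-1}|\widetilde\nu_q(b)|^p\,W(\xi-b/q).
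\end{equation}
The case $p=4$ and \eqref{5.2} give the first bound in \eqref{c}.

For the second we use the \emph{majorant principle}: if $|F_1|\le F_2$ on $\mathbb R/\Z$, then the Fourier coefficients of $F_1$ have $\ell^4$ norm at most that of the coefficients of $F_2$. This holds because $|F_1*F_1|\le F_2*F_2$. The numbers $c(h)$ are the Fourier coefficients of $M|\widehat f|^2$, so the case $p=2$ of \eqref{5.4} gives
\begin{equation}\label{5.5}
\sum_hc(h)^4\ll L^{-4}\sum_he^{-|h|/M}\,|\E_qc_q(h)|^4,
\end{equation}
where
\[
c_q(h)=\sum_b|\widetilde\nu_q(b)|^2e(bh/q)=\frac1q\sum_{y\bmod q}\nu_q(y)\nu_q(y+h).
\]
We always have $c_q(h)\lesssim L$. If $q\nmid h$, then completion and Weil's bound show that $|S_q\cap(S_q-h)|\lesssim Q/L^2+Q^{1/2}$, and so $c_q(h)\lesssim1$. Hence $\E_qc_q(h)\lesssim1$ for $0<|h|\le Q^2$, while larger $h$ are negligible. By \eqref{LS} and \eqref{5.2},
\[
\sum_{|h|\le Q^2}|\E_qc_q(h)|^2\lesssim Q/L=M/L^2 .
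\]
The right side of \eqref{5.5} is therefore $\lesssim L^{-4}(L^4+M/L^2)\ll M/L^6$. \qed

\section{Proof of Proposition \ref{local}}

We begin by counting cubes in a set of inverses. For $\omega\in\{0,1\}^3$ define the linear form $\ell_\omega(\mathbf x)=x_0+\omega_1x_1+\omega_2x_2+\omega_3x_3$.

\begin{lemma}\label{cubes}
The number of $\mathbf x\in\F_q^4$ such that all eight values $\ell_\omega(\mathbf x)$ are inverses of integers in $[1,N]$ is $O(N^8/q^4)$.
\end{lemma}

\begin{proof}
Put $K=\lfloor q/(2N)\rfloor\le q^{1/5}$. Majorizing $[1,N]$ by a Fej\'er kernel, we see that it is enough to prove
\begin{equation}\label{6.1}
\sum_{|s_\omega|\le K}|S(s)|\ll q^4,\qquad\text{where}\quad S(s)=\sum_{\substack{\mathbf x\in\F_q^4\\ \text{all }\ell_\omega(\mathbf x)\ne0}}e\Big(\frac1q\sum_\omega s_\omega\overline{\ell_\omega(\mathbf x)}\Big).
\end{equation}
By Lemma \ref{FK} we have $S(s)\ll q^2$ for all but $O(K^7)$ of these $s$.

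For a set $\Omega$ of vertices write $F_\Omega=\sum_{i\in\Omega}s_i\prod_{j\in\Omega\setminus\{i\}}\ell_j$. Let $F=F_\Omega$ with $\Omega$ the support of $s$. Summing along lines through the origin gives $S(s)=qZ-q^3+O(q^2)$, where $Z$ counts the zeros of $F$ in $\PP^3(\F_q)$ that lie off the eight planes $\ell_\omega=0$. Thus $S(s)\ll q^3$ for $s\ne0$. If $|\Omega|\ge6$ and $F$ is absolutely irreducible, then the Lang--Weil estimate $Z=q^2+O(q^{3/2})$ gives $S(s)\ll q^{5/2}$. We claim that this covers all but $O(K^5)$ values of $s$. Granting the claim, the sum in \eqref{6.1} is $\ll q^4+K^5q^3+K^7q^{5/2}+K^8q^2\ll q^4$.

To prove the claim we may suppose that $|\Omega|\ge6$. Any three of the planes meet in a single point $P$, and at most one more plane passes through $P$. Let $\Omega_P\subseteq\Omega$ index the planes through $P$. The lowest order term of $F$ at $P$ is a nonzero multiple of $F_{\Omega_P}$. Call a triple in $\Omega$ \emph{good} if the corresponding $F_{\Omega_P}$ is absolutely irreducible.

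If $|\Omega_P|=3$ then $F_{\Omega_P}$ is a nondegenerate conic, so the triple is good. If $|\Omega_P|=4$, the four vertices form a parallelogram, and after changing signs we have $\ell_1+\ell_2+\ell_3+\ell_4=0$. A line contained in the plane cubic $F_{\Omega_P}=0$ can meet $\ell_i=0$ only where another $\ell_j$ vanishes. After relabelling it is therefore the line $\ell_1+\ell_2=0$, and this forces $s_1=s_2$ and $s_3=s_4$. So a bad quadruple imposes two linear conditions on $s$, and two bad quadruples impose at least three. Discarding $O(K^5)$ values of $s$, we may assume that all bad triples lie in a single quadruple.

Suppose now that $F=F'F''$ with both factors non-constant. On the plane $\ell_i=0$ we have $F=s_i\prod_{j\ne i}\ell_j$. So each line $\ell_i=\ell_j=0$ lies on one of the two factors, and each factor contains such a line. At the point of a good triple only one factor vanishes, so the three lines through that point lie on that factor and not on the other. Since $|\Omega|\ge6$, any two of the lines are joined by a chain of good triples. One factor therefore contains none of the lines, which is a contradiction.
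\end{proof}

Put $\Psi(b,h)=q^{-1}\sum_y\sigma_q(y)\sigma_q(y+h)e(-by/q)$. The quantity $q^{-1}\sum_{b,h}|\Psi(b,h)|^4$ is the eighth power of the $U^3$ norm of $\sigma_q$ on $\F_q$. Now $|\sigma_q|\le1+(Q/N)\ind_{\{a_q\bar n\,:\,n\le N\}}$. So Lemma \ref{cubes} and the triangle inequality for this norm give
\begin{equation}\label{6.2}
q^{-1}\sum_{b,h}|\Psi(b,h)|^4\ll1 .
\end{equation}

The group $\F_q^\times$ acts on functions on $\F_q^2$ by $\Psi(b,h)\mapsto\Psi(b\bar d,dh)$. Let $\mathcal A$ be the average of this action over $1\le d\le D$, and let $\mathcal A_0$ be its average over the whole group. Then $\Phi_q=\mathcal A\Psi$. By \eqref{4.2} the operator $\mathcal A-\mathcal A_0$ has norm at most $D^{-1/5}$ on $\ell^2$, and it has norm at most $2$ on $\ell^\infty$. By interpolation its norm on $\ell^4$ is $O(D^{-1/10})$. In view of \eqref{6.2}, it remains only to bound $\mathcal A_0\Psi$.

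We may write $\sigma_q=\sum_{\chi\ne\chi_0}z_\chi\chi$, with $\sum|z_\chi|^2\ll Q/N\le Q^{1/5}$. Then
\[
\mathcal A_0\Psi(b,h)=\sum_{\chi\ne\chi_0}|z_\chi|^2\,\frac1q\sum_y\overline\chi(y)\chi(y+h)e(-by/q).
\]
By Weil's bound the sum over $y$ is $O(q^{1/2})$ unless $b=h=0$. Hence $q^{-1}\sum|\mathcal A_0\Psi|^4\ll Q^{-1/5}\le D^{-2}$. \qed

\section{Proof of Proposition \ref{U3}}

By Parseval's identity,
\[
M^4\theta=\sum_{s,t}\Big(\sum_mf(m)f(m+s)f(m+t)f(m+s+t)\Big)^2 .
\]
In the first factor only, substitute $f(m)=\E_qD^{-1}\sum_d\gamma(d)\phi(m)\sigma_q(dm)$, and apply Cauchy--Schwarz in $q$ and $d$. This removes $\gamma$. On expanding the square we obtain
\begin{equation}\label{7.1}
\theta\le M^{-4}\sum_{h,m,s,t}\rho_h(m)f_h(m+s)f_h(m+t)f_h(m+s+t)\le\sum_h\int|\widehat{\rho_h}|\,|\widehat{f_h}|^3,
\end{equation}
where
\[
\rho_h(m)=\phi(m)\phi(m+h)\,\E_q\sum_{b\bmod q}\Phi_q(b,h)e(bm/q).
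\]
Thus $\widehat{\rho_h}(\xi)\ll\E_q\sum_b|\Phi_q(b,h)|W(\xi-b/q)$. The essential point is that $\Phi_q(b,h)$ depends only on $h$ modulo $q$. Put $U_q(\xi,h_0)=\sum_{h\equiv h_0\,(q)}|\widehat{f_h}(\xi)|^2$. Then \eqref{7.1} gives
\[
\theta\ll\E_q\sum_{b,h_0\bmod q}\int W(\xi-b/q)\,|\Phi_q(b,h_0)|\,U_q(\xi,h_0)^{3/2}\,d\xi .
\]
Since $\int W=\pi/M$, H\"older's inequality and Proposition \ref{local} yield
\begin{equation}\label{7.2}
\theta\ll\big(L^{-1}D^{-2/5}\big)^{1/4}\,\Sigma^{3/4},
\end{equation}
where
\[
\Sigma=\E_q\sum_{b\bmod q}\int W(\xi-b/q)\sum_{h\equiv h'\,(q)}|\widehat{f_h}(\xi)|^2|\widehat{f_{h'}}(\xi)|^2\,d\xi .
\]
We divide $\Sigma$ into three parts.

The terms with $h=h'$ and $b\ne0$ contribute $O(\theta/L)$, by \eqref{5.3}.

For the terms with $h=h'$ and $b=0$, note that $\widehat{f_h}(\xi)=M\int\widehat f(\zeta)\widehat f(\xi-\zeta)e(h\zeta)\,d\zeta$, and that $2|\widehat f(\zeta)\widehat f(\xi-\zeta)|\le|\widehat f(\zeta)|^2+|\widehat f(\xi-\zeta)|^2$. The majorant principle gives $\sum_h|\widehat{f_h}(\xi)|^4\le\sum_hc(h)^4$ for every $\xi$. By \eqref{c} these terms contribute $\lesssim L^{-6}$.

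For the terms with $h\ne h'$ we use $\sum_bW(\xi-b/q)\ll1$, and the fact that $O(1)$ primes $q$ divide $h-h'$. Expanding the square shows that $\sum_h|\widehat{f_h}(\xi)|^2=\sum_sc(s)^2e(s\xi)$. So, again by \eqref{c}, these terms contribute
\[
\ll\frac1Q\int\Big(\sum_h|\widehat{f_h}(\xi)|^2\Big)^2d\xi=\frac1Q\sum_sc(s)^4\lesssim L^{-5}.
\]

Now \eqref{7.2} becomes $\theta\lesssim L^{-1}D^{-1/10}(\theta+L^{-4})^{3/4}$, and the proposition follows. \qed

\section{Proof of Proposition \ref{fourth}}

Let $j_1,j_2,j_3$ be distinct integers, and let $\mathcal I$ be an interval of length $O(R)$. We detect $r\in\mathcal I$ by a Fourier integral and apply Poisson summation. For finitely supported $F_1,F_2,F_3$ this gives
\begin{equation}\label{8.1}
\sum_m\sum_{r\in\mathcal I}\prod_{i=1}^3F_i(m+j_ir)\lesssim M^3\sup_{\mathcal H}\int_{\mathcal H}\prod_{i=1}^3|\widehat{F_i}(\xi_i)| .
\end{equation}
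Here $\mathcal H$ runs over the cosets of the subgroup $\{\sum\xi_i=\sum j_i\xi_i=0\}$ of $(\mathbb R/\Z)^3$, each with its uniform probability measure. The annihilator of this subgroup consists of the vectors $(m+j_ir)_{i\le3}$. So if $u,u'\ge0$ are Lipschitz functions with Fourier coefficients $u[n]$ and $u'[n]$, then
\begin{equation}\label{8.2}
\int_{\mathcal H}u(\xi_1)u'(\xi_2)\le\sum_{n\in\Z}\big|u[(j_1-j_3)n]\big|\,\big|u'[(j_2-j_3)n]\big| .
\end{equation}
For the same reason each $\xi_i$ is uniformly distributed.

Expanding $B(r,a)^2$ gives $\mathcal B=2\Sigma_2+4\Sigma_3+\Sigma_4$, where $\Sigma_k$ comes from the terms involving exactly $k$ distinct integers. By the divisor bound and \eqref{w},
\[
\Sigma_2\lesssim\Big(\sum_mf(m)^2\Big)^2\lesssim M^2=\frac{M^2J^2}{LD}.
\]
Next, $\Sigma_3$ consists of $O(J^2)$ sums of the form \eqref{8.1}, with $F_1=f^2$ and $F_2=F_3=f$. We have $\sum f^4\lesssim ML^{3/2}$ by \eqref{4.4} and \eqref{w}. So H\"older's inequality and \eqref{c} give
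\[
\Sigma_3\lesssim J^2M^3\Big(\int|\widehat{f^2}|^2\Big)^{1/2}\Big(\int|\widehat f|^4\Big)^{1/2}\lesssim M^2J^2L^{-5/4}.
\]
Both bounds are acceptable.

Finally $\Sigma_4=\sum_{\mathbf j}\sum_mf(m)\sum_r\prod_{i\le3}f(m+j_ir)$, where $\mathbf j$ runs over triples of distinct nonzero integers of size $O(J)$. Apply Cauchy--Schwarz in $\mathbf j$ and $m$, and call the two copies of the inner variable $r$ and $r+h$. Then
\begin{equation}\label{8.3}
\Sigma_4^2\lesssim J^3M\sum_{|h|\le3R}\ \sum_{\mathbf j}\Big|\sum_m\sum_{r\in\mathcal I_h}\prod_{i=1}^3f_{j_ih}(m+j_ir)\Big|
\end{equation}
for certain intervals $\mathcal I_h\subseteq(R,4R]$. When $h=0$ we bound one factor by $\lesssim L^2$ and treat the other two by the divisor bound. The sum over $\mathbf j$ is then $\lesssim L^2J^2M^2$.

When $h\ne0$ we use \eqref{8.1}, and put $u_k=|\widehat{f_k}|^{3/2}$. We have $abc\le(ab)^{3/2}+(bc)^{3/2}+(ca)^{3/2}$ for non-negative $a,b,c$. So by \eqref{8.2} and symmetry the sum over $\mathbf j$ is
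\[
\lesssim M^3\sum_{\mathbf j}\sum_{n\in\Z}\big|u_{j_1h}[(j_1-j_3)n]\big|^2\lesssim M^3\sum_{j_1}\Big(J^2\Big(\int u_{j_1h}\Big)^2+J\int u_{j_1h}^2\Big)+Q^{-10}.
\]
The first term comes from $n=0$. For $n\ne0$ we applied the divisor bound to $(j_1-j_3)n$; frequencies beyond $Q^{100}$ are negligible, since $u_k$ has Lipschitz constant $O(Q^2)$. Now sum over $h$, and apply the divisor bound to $j_1h$. By \eqref{8.3},
\begin{equation}\label{8.4}
\frac{\Sigma_4^2}{M^4J^4}\lesssim\frac{JL^2}M+J\sum_k\Big(\int u_k\Big)^2+\sum_k\int|\widehat{f_k}|^3 .
\end{equation}
By H\"older's inequality, Minkowski's inequality and \eqref{w},
\[
\sum_k\Big(\int u_k\Big)^2\le\frac1{M^3}\sum_k\Big(\sum_mf(m)^2f(m+k)^2\Big)^{3/2}\le\frac1{M^3}\Big(\sum f^2\Big)^{3/2}\sum|f|^3\lesssim\sqrt{\frac LM}.
\]
So by \eqref{4.1} the first two terms on the right of \eqref{8.4} are $\lesssim L^{-2}D^{-2}$. Since $\sum_k\int|\widehat{f_k}|^2\lesssim1$, the last term is $\lesssim\theta^{1/2}$, which is $\lesssim L^{-2}D^{-1/20}$ by Proposition \ref{U3}. This proves Proposition \ref{fourth}, and with it Proposition \ref{tri}. \qed

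\bigskip
\begin{center}{\bf Part II: Two smooth variables}\end{center}

\section{Proof of Proposition \ref{two}}

For $t\in\F_q$ put $\Kl(t)=\sum_{m\in\F_q^\times}e((m+t\bar m)/q)$. We need to save a little over the operator norm of the matrix $\Kl(ah\bar m)$.

\begin{lemma}\label{bil}
Let $H=q^{9/10}$ and $q\nmid a$. For any complex numbers $\alpha_m$ and $\beta_h$,
\[
\sum_{1\le m\le H}\ \sum_{1\le|h|\le H}\alpha_m\beta_h\Kl(ah\bar m)\lesssim q^{1-1/3600}\|\alpha\|_2\|\beta\|_2 .
\]
\end{lemma}

The proposition follows quickly from this. By Poisson summation, the sum of $\alpha*v_1*v_2$ over the class $a$ is
\[
\frac{N_1N_2}{q^2}\sum_m\alpha(m)\sum_{h_1,h_2}\widehat{V_1}\Big(\frac{h_1N_1}q\Big)\widehat{V_2}\Big(\frac{h_2N_2}q\Big)\sum_{u\in\F_q^\times}e\Big(\frac{h_1u+ah_2\overline{mu}}q\Big),
\]
where the hats now denote Fourier transforms on $\mathbb R$. The terms with $q\mid h_1h_2$ do not depend on $a$, so they do not affect $\Delta$. In the remaining terms the inner sum is $\Kl(ah_1h_2\bar m)$, and we may assume that $|h_1h_2|\lesssim q^2/(N_1N_2)\ll q^{5/6}$. Lemma \ref{bil} bounds their total by $\lesssim(AN_1N_2)^{1/2}q^{-1/3600}$.

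To prove the lemma we show that one large singular value would produce many, and we count these by a trace. This strategy goes back to Sarnak and Xue \cite{SX}. Dilations are used to lengthen a bilinear form in \cite{HB} and \cite{Y}, and traces have been applied to Kloosterman matrices by Blomer and Pascadi \cite{BP}. The required trace bound is proved in the next section.

\begin{lemma}\label{trace}
Let $n\ge2$, let $s_1,\dots,s_n\in\F_q^\times$, and let $t_1,\dots,t_n\in\F_q$ be distinct. Reading indices modulo $n$, we have
\[
\sum_{y_1,\dots,y_n}\ \prod_{i=1}^n\Kl\Big(\frac{s_i}{y_i+t_i}-\frac{s_i}{y_{i+1}+t_i}\Big)\ll_nq^n,
\]
where $y_i$ runs over $\PP^1(\F_q)\setminus\{-t_i,-t_{i-1}\}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bil}]
We work in $\ell^2(\PP^1(\F_q))$, and put $k=\lfloor q^{1/30}\rfloor$ and $n=60$. For $m\in\F_q^\times$ let $\varphi_m(y)=q^{-1/2}e(-a\bar m\bar y/q)$ for $y\ne0$, where $\overline\infty=0$, and let $\varphi_m(0)=0$. These vectors are orthonormal. Let $\Pi$ be the Hermitian operator that vanishes on their orthogonal complement and multiplies $\varphi_m$ by
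\[
\Big|\frac1k\sum_{s=1}^ke\Big(\frac{sm}q\Big)\Big|^2-\frac1k .
\]
For $y,y'\ne0$ its kernel is $(qk^2)^{-1}\sum_{s\ne s'}\Kl(a(s-s')(\overline{y'}-\bar y))$. Let $\Pi_t$ be the conjugate of $\Pi$ by the translation $y\mapsto y+t$. Lemma \ref{trace} shows that $\tr(\Pi_{t_1}\cdots\Pi_{t_n})\ll1$ whenever the $t_i$ are distinct.

We claim that $X=k^{-1}\sum_{t=1}^k\Pi_t$ satisfies
\begin{equation}\label{9.1}
\tr X^n\ll1 .
\end{equation}
(Compare Pisier's inequality \cite{Pis}.) Colour $1,\dots,k$ independently and uniformly with $n$ colours, and let $Y_j$ be $n/k$ times the sum of the $\Pi_t$ of colour $j$. For every colouring, $\tr(Y_1\cdots Y_n)\ll1$. Also $Y_j-X=k^{-1}\sum_t\epsilon_t\Pi_t$, where the $\epsilon_t$ are independent, bounded and of mean zero. On expanding, the expectation of $\tr(Y_j-X)^n$ is $O(qk^{-n/2})=O(1)$. So for some colouring all the Schatten norms $\|Y_j-X\|_n$ are bounded. H\"older's inequality for these norms then gives $\|X\|_n^n\ll\sum_{j<n}\|X\|_n^j$, which proves \eqref{9.1}.

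Now assume that $\|\beta\|_2=1$. For $1\le d\le k$ define unit vectors $v_d(y)=q^{-1/2}\sum_h\beta_he(hdy/q)$, with $v_d(\infty)=0$. Then
\[
\langle v_d,\varphi_{dm}\rangle=\frac1q\sum_h\beta_h\Kl(ah\bar m),
\]
whatever the value of $d$. Let $E$ be the sum over $m\le H$ of the squared modulus of this quantity. Since $Hk^2/q\le1/k$, the eigenvalue of $\Pi$ on each such $\varphi_{dm}$ is $1-O(1/k)$. All its eigenvalues are at least $-1/k$. Moreover a translation by $t\le k$ moves $v_d$ by $O(1/k)$. Hence
\[
\langle Xv_d,v_d\rangle\ge E-O(1/k)\qquad(1\le d\le k).
\]
The divisor bound gives $\|\sum_dz_dv_d\|^2\lesssim\sum_d|z_d|^2$ for all complex $z_d$. So by Jensen's inequality and \eqref{9.1},
\[
\sum_{d\le k}\langle Xv_d,v_d\rangle^n\le\sum_{d\le k}\langle X^nv_d,v_d\rangle\lesssim\tr X^n\ll1 .
\]
Therefore $E\lesssim k^{-1/60}\ll q^{-1/1800}$, and Cauchy--Schwarz completes the proof.
\end{proof}

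\section{Proof of Lemma \ref{trace}}\label{sec:sheaf}

Let $\mathcal K$ be the Kloosterman sheaf, extended to $\A^1$ by direct image \cite{Ka1}. Its trace function is $-\Kl$. On $\mathbb G_m$ it is lisse of rank $2$ and pure of weight $1$, with determinant $\Ql(-1)$. At $\infty$ it is totally wild, with Swan conductor $1$. At $0$ it has unipotent monodromy and stalk $\Ql$. By the Euler characteristic formula, $H_c^*(\A^1,\mathcal K)=H^*(\A^1,\mathcal K)=0$.

Given an open immersion $j$, call a sheaf \emph{clean} at a boundary point if the stalk of $Rj_*$ vanishes there. We use smooth base change and the K\"unneth formula for $Rj_*$ \cite{SGA}. Being totally wild, $\mathcal K$ is clean at $\infty$. It follows that $\mathcal G=\mathcal K(X-Y)$, on $\A^2\subset(\PP^1)^2$, is clean at every boundary point other than $(\infty,\infty)$. It is clean at that point too, because $H_c^*(\A^2,\mathcal G)$ and $H^*(\A^2,\mathcal G)$ both vanish.

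Let $j:U\to(\PP^1)^n$ be the inclusion of the variety of summation, which is affine. Let $z_i$ be the argument of the $i$th Kloosterman sum, and put $\mathcal F=\bigotimes_i\mathcal K(z_i)$. We claim that $\mathcal F$ is clean except at the $n$ points $P_i=(-t_i,\dots,-t_i)$.

Fix a geometric point of the boundary. Near it the $i$th factor is lisse, unless one of the following holds.
\begin{itemize}
\item[(a)] $y_i=y_{i+1}\ne-t_i$. The factor is pulled back from $\A^1$ by $z_i$, whose differential is a nonzero multiple of $dy_i-dy_{i+1}$ in a common local coordinate.
\item[(b)] Exactly one of $y_i,y_{i+1}$, say $y_v$, equals $-t_i$. The factor is pulled back by the map $z_i$ to $\PP^1$, which takes the value $\infty$. The differential of $1/z_i$ is a nonzero multiple of $dy_v$.
\item[(c)] $y_i=y_{i+1}=-t_i$. The factor is the pullback of $\mathcal G$ by a map to $(\PP^1)^2$, whose components have differentials proportional to $dy_i$ and $dy_{i+1}$.
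\end{itemize}
At least one index is of type (b) or (c). The differentials listed can therefore be dependent only if a run $y_v=y_{v+1}=\dots=y_{v'}$, linked by indices of type (a) and possibly of length one, has both $y_v=-t_{v-1}$ and $y_{v'}=-t_{v'}$. Since the $t_i$ are distinct, this happens only at the points $P_i$. At any other boundary point the product of the maps above is smooth. There $\mathcal F$ is the tensor product of a lisse sheaf and the pullback of an external product with at least one clean factor. This proves the claim.

Next consider the stalk of $Rj_*\mathcal F$ at one of the exceptional points, say $P_n$. On the henselization of $\A^1$ at $0$, the sheaf $\mathcal K$ has the subsheaf $\Ql$, and the quotient is $\Ql(-1)$ extended by zero. That quotient is the kernel of the map from $\Ql(-1)$ to its stalk at $0$. Apply this to the first $n-1$ factors. We find that near $P_n$ the sheaf $\mathcal F$ is built, through exact triangles, from shifts of the sheaves $\mathcal K(z_n)(-k)$ restricted to
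\[
Z_T=\{y_i=y_{i+1}\text{ for all }i\in T\},\qquad T\subseteq\{1,\dots,n-1\},\quad0\le k\le n-1 .
\]
If $T$ is a proper subset, then $y_n$ and $y_1$ are independent coordinates on $Z_T$. The corresponding piece is then clean, because $\mathcal G$ is. If $T$ is the whole set, then $Z_T$ is the diagonal, on which $z_n=0$. The piece is then $\Ql(-k)$ on a punctured curve, and it contributes $\Ql(-k)$ and $\Ql(-k-1)$ to the stalk. So all Frobenius eigenvalues on the stalks at the $P_i$ have modulus at most $q^n$.

By Artin's vanishing theorem, $H^i(U,\mathcal F)=0$ for $i>n$. For such $i$, therefore, $H^i_c(U,\mathcal F)$ is a quotient of the degree $i-1$ part of these stalks, and its eigenvalues have modulus at most $q^n$. For $i\le n$ the same bound follows from Deligne's theorem \cite{Del}, since $\mathcal F$ is mixed of weights at most $n$. Finally, up to a shift, $H_c^*(U,\mathcal F)$ is the cohomology of an Artin--Schreier sheaf on $U\times\mathbb G_m^n$, and this variety and the phase are defined by polynomials of bounded degree. Its total dimension is thus $O_n(1)$, by \cite[Theorem 12]{Ka2}. The trace formula now gives the lemma, and the proof of Theorem \ref{main} is complete. \qed

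\end{document}
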